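\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Card}{Card}
\title{Interval exchanges, skew products\\ and the M\"obius function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Sarnak's conjecture on M\"obius disjointness for every exchange of
three intervals, without any Diophantine condition. The result holds
uniformly in the initial point and in almost all short intervals. It extends
to all skew products of these transformations with a finite group by a step
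function.
\end{abstract}
\tableofcontents

\section{Introduction}
Berth\'e, De Felice, Dolce, Leroy, Perrin, Reutenauer and
Rindone~\cite{BDDLPRR} showed that decoding a regular interval exchange
transformation $T$ by a maximal bifix code gives another regular interval
exchange. They identified it as a first return map of a skew product of $T$
with a finite group. The simplest decodings, by blocks of length $p$, give
the powers $T^p$.

The way these powers compare for different primes $p$ is tied to a question
of number theory. Let $\mu$ be the M\"obius function. Sarnak~\cite{Sarnak}
conjectured that
\begin{displaymath}
\frac1N\sum_{n\le N}\mu(n)\,g(U^n\xi)\longrightarrow0
\end{displaymath}
for every system $U$ of zero topological entropy, every continuous function
$g$ and \emph{every} point $\xi$. For rotations, this is a theorem of
Davenport~\cite{Davenport}. Exchanges of three intervals are the next case
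among interval exchanges, and they have received much attention.

Bourgain~\cite{Bourgain} proved the conjecture for a class of exchanges of
three intervals. Ferenczi and Mauduit~\cite{FM} constructed further examples,
on any number of intervals. Chaika and Eskin~\cite{CE} treated the exchanges
of three intervals satisfying a Diophantine condition of full measure, and
Kanigowski, Lema\'nczyk and Radziwi\l\l~\cite{KLR} treated almost every
interval exchange. Frantzikinakis and Host~\cite{FH} obtained a result valid
for all interval exchanges, but only for logarithmic averages. To our
knowledge, the conjecture itself has remained open for the family of all
exchanges of three intervals.

Our main result (Theorem~\ref{thMain}) settles this case. It applies to every
interval exchange having an irrational rotation as a first return map, and to
every skew product of such a transformation with a finite group by a step
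function. Thus it also covers the skew products of Veech~\cite{Veech},
including those which are not uniquely ergodic, and the skew products
attached in~\cite{BDDLPRR} to the bifix codes of a Sturmian set.

The proof rests on a group $\Delta$, generated by the monodromies of the
small rectangles which remain visible under renormalization. Passing from
$U$ to $U^p$ multiplies the area of these rectangles by $p^2$. Since
$p^2\ne q^2$, the joinings of $U^p$ and $U^q$ are forced to be invariant
under $\Delta$ acting on one coordinate (Theorem~\ref{thJoinings}). The part
of the system which $\Delta$ does not move has a spectrum of dimension zero
(Theorem~\ref{thSpectrum}), and such a spectrum is orthogonal to $\mu$.

Several ingredients come from earlier work. The reduction to pairs of prime
powers is the criterion of K\'atai~\cite{Katai} and Bourgain, Sarnak and
Ziegler~\cite{BSZ}. Powers of an exchange of three intervals are compared
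along the denominators of a rotation in~\cite{CE}. Symmetries of a joining
are obtained from almost invariant sets in the work of del Junco, Rahe and
Swanson~\cite{dJRS} and of Ratner~\cite{Ratner}. The number-theoretic input
is an estimate of Matom\"aki, Radziwi\l\l{} and Tao~\cite{MRT}, whose power
saving was applied to systems of small complexity by Huang, Wang and
Ye~\cite{HWY}. What is added here is the comparison of areas and the
complementary bound on the spectrum, which together leave no parameter out.
We do not prove the conjecture for arbitrary interval exchanges.

The sections are arranged in the following way.

Section~\ref{secIET} introduces towers over a rotation and their skew
products. We put them in a normal form and describe their invariant measures.

Section~\ref{secMobius} contains two criteria for orthogonality to $\mu$, one
spectral (Proposition~\ref{propDimZero}) and one in terms of joinings
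(Proposition~\ref{propKatai}).

In Section~\ref{secRectangles} we define the group $\Delta$ and prove
Theorems~\ref{thJoinings} and~\ref{thSpectrum}.

In Section~\ref{secMain} we deduce the main result and apply it to natural
codings and to bifix codes.

\section{Interval exchanges and skew products}\label{secIET}
We keep the terminology of~\cite{BDDLPRR}. In particular, a
\emph{semi-interval} is a set $[a,b[$ with $a<b$. A \emph{step function} is a
function constant on each element of a finite partition into semi-intervals.
We write $\GT=\R/\Z$ and $e(\theta)=e^{2i\pi\theta}$, and $\|\theta\|$ denotes
the distance from $\theta$ to $\Z$.

\subsection{Towers over a rotation}
Let $T$ be an interval exchange transformation on a semi-interval $I$. We say
that $T$ is a \emph{tower over a rotation} if there is a semi-interval
$J\subset I$, entered by every forward orbit within a bounded time, such that
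the first return map to $J$ is an irrational rotation of the circle obtained
by identifying the ends of $J$. The return time $r$ is then a step function,
and each point of $I$ is uniquely written $T^i(x)$ with $x\in J$ and
$0\le i<r(x)$.

\begin{proposition}\label{propThree}
Let $T$ be an exchange of at most three intervals. Then $I$ is a finite union
of invariant semi-intervals, on each of which $T$ has finite order or is a
tower over a rotation.
\end{proposition}
\begin{proof}
After splitting $I$, we may assume that the permutation is indecomposable.
Then $T$ is a rotation, or it reverses the order of three intervals
$I_a<I_b<I_c$. In the second case, if $|I_a|=|I_c|$, then $T^2$ is the
identity. Otherwise, remove from $I$ the shorter of $I_c$ and $T(I_a)$. The
first return map to the remaining semi-interval has return time at most $2$.
It sends the order $abc$ to $cab$, or the order $acb$ to $cba$, and thus it is
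a rotation. If this rotation is rational, $T$ has finite order.
\end{proof}

Let $G$ be a permutation group on a finite set $Q$ and let $\chi:I\to G$ be a
step function. The \emph{skew product} of $T$ by $\chi$ is the transformation
of $I\times Q$ defined by
\begin{displaymath}
(z,q)\mapsto(T(z),q\chi(z)).
\end{displaymath}
The discontinuities of $\chi$ are arbitrary.

\begin{example}
Let $T$ be an irrational rotation and let $\Card(Q)=2$. Let $\chi$ be the
transposition on $[0,\beta[$ and the identity elsewhere. Veech~\cite{Veech}
showed that this skew product may be minimal without being uniquely ergodic.
\end{example}

\subsection{A normal form}\label{secNormal}
Let $\alpha$ be irrational, let $G$ be a finite group of order $d$, and let
$r:\GT\to\{1,2,\ldots\}$ and $\psi:\GT\to G$ be step functions. Set
\begin{displaymath}
Y=\{(x,i,\gamma)\mid x\in\GT,\ 0\le i<r(x),\ \gamma\in G\}
\end{displaymath}
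and
\begin{displaymath}
U(x,i,\gamma)=\begin{cases}(x,i+1,\gamma)&\text{if }i+1<r(x),\\
(x+\alpha,0,\gamma\psi(x))&\text{otherwise.}\end{cases}
\end{displaymath}
Every skew product of a tower over a rotation is covered by such a system.
Indeed, identify $J$ with $\GT$ and set
$\psi(x)=\chi(x)\chi(Tx)\cdots\chi(T^{r(x)-1}x)$. For each $q\in Q$, the map
\begin{equation}\label{eqFactor}
(x,i,\gamma)\mapsto\bigl(T^ix,\ q\gamma\chi(x)\cdots\chi(T^{i-1}x)\bigr)
\end{equation}
sends orbits of $U$ onto orbits of the skew product. It pulls back step
functions to step functions, and the images of these maps cover $I\times Q$.

Until Section~\ref{secMain}, we work with a fixed transformation $U$ of this
form. The group $G$ acts on $Y$ by left multiplication on the last coordinate,
and this action commutes with $U$. Thus the group $\Gamma=\Z\times G$ acts on
$Y$ by $(a,g)\xi=U^a(g\xi)$. We identify $G$ with $\{0\}\times G$.

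\subsection{Invariant measures}
Let $m$ be the normalized Lebesgue measure on $Y$. A \emph{joining} of $U^p$
and $U^q$ will mean any probability measure on $Y\times Y$ invariant under
$U^p\times U^q$.

\begin{proposition}\label{propMeasures}
Any probability measure invariant under $U^p$ is at most $pd\,m$. Moreover,
for any step function $g$ on $Y$,
\begin{equation}\label{eqDomination}
\limsup_{M\to\infty}\ \sup_{\xi\in Y}\frac1M\sum_{i=1}^M|g(U^i\xi)|
\le d\int|g|\,dm.
\end{equation}
\end{proposition}
\begin{proof}
Forgetting $\gamma$, we obtain a tower over the rotation of angle $\alpha$. It
has a unique invariant probability measure and, by Weyl's theorem, the
averages of step functions along its orbits converge uniformly. Applied to
$\sum_\gamma|g(x,i,\gamma)|$, this gives~\eqref{eqDomination}. Next, average a
measure invariant under $U^p$ over the $pd$ maps $(a,g)$ with $0\le a<p$. The
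result is invariant under $U$ and $G$, and thus it equals $m$.
\end{proof}

It follows from~\eqref{eqDomination} that a weak limit of averages along
longer and longer orbit segments of $U$, or of $U^p\times U^q$, has absolutely
continuous marginals. Hence the discontinuities play no role. Such a limit is
invariant, and the integrals of step functions, or of products of step
functions of the two coordinates, pass to the limit.

It also follows that $U$ has at most $d$ ergodic measures. They are the
normalized restrictions of $m$ to invariant sets forming a partition of $Y$,
which we call the \emph{components}. We choose these sets so that $G$ permutes
them.

A sequence of sets $E_j$ is \emph{almost invariant} for a transformation $W$
preserving a probability measure $\rho$ if
$\rho(E_j\mathbin{\triangle}W^{-1}E_j)\to0$.

\begin{lemma}\label{lemAlmost}
If $\rho$ is ergodic and $(E_j)$ is almost invariant, then for any
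$F\in L^1(\rho)$ one has
$\int_{E_j}F\,d\rho-\rho(E_j)\int F\,d\rho\to0$.
\end{lemma}
\begin{proof}
A weak limit in $L^2(\rho)$ of the functions $\one_{E_j}-\rho(E_j)$ is
invariant and has mean zero, so it vanishes. This proves the statement for
$F\in L^2(\rho)$, and the general case follows by density.
\end{proof}

\section{The M\"obius function}\label{secMobius}
\subsection{A seminorm}
For a step function $g$ on $Y$, set
\begin{displaymath}
\|g\|_\mu=\limsup_{M\to\infty}\ \limsup_{N\to\infty}\ \frac1N\sum_{n\le N}\
\sup_{\xi\in Y}\Bigl|\frac1M\sum_{i=1}^M\mu(n+i)g(U^i\xi)\Bigr|.
\end{displaymath}
This is a seminorm and $\|g\|_\mu\le d\|g\|_2$ by~\eqref{eqDomination}. Thus
it extends to a continuous seminorm on $L^2(m)$. Our aim is to show that it
vanishes identically.

Cut the positive integers into consecutive blocks of length $M$, the first one
being possibly shorter. An \emph{$M$-sequence} for $g$ is a sequence $u$ which
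has on each block the form $u(n)=c\,g(U^n\xi)$, where $\xi\in Y$ and the
complex number $c$ of modulus $1$ depend on the block. Choose the best of the
$M$ ways of cutting and, on each block, the best $\xi$ and $c$. We find
$M_j$-sequences $u_j$ and integers $N_j$, with $M_j\to\infty$ and
$N_j/M_j\to\infty$, such that
\begin{equation}\label{eqTest}
\|g\|_\mu\le\liminf_{j\to\infty}\Bigl|\frac1{N_j}\sum_{n\le N_j}\mu(n)u_j(n)\Bigr|.
\end{equation}

\subsection{Spectral measures of dimension zero}
The statement below is the particular case of~\cite[Lemma 2.2 and
Theorem 2.3]{MRT} where the multiplicative function is $\mu$ and the parameter
$W$ is $H^\kappa$. The set $\mathcal S$ is the set of integers with a typical
factorization defined there, with $P_1=W^{200}$ and $Q_1=H/W^3$.

\begin{theorem}[Matom\"aki, Radziwi\l\l, Tao]\label{thMRT}
There is an absolute constant $C_0$ with the following property. Let
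$0<\kappa\le1/300$, let $H$ be an integer large enough in terms of $\kappa$,
and let $N$ be large enough in terms of $\kappa$ and $H$. Then there is a set
$\mathcal S\subset\{1,\ldots,N\}$, missing at most $C_0\kappa N$ integers,
such that $w=\mu\one_{\mathcal S}$ satisfies
\begin{displaymath}
\sum_{n\in\Z}\Bigl|\frac1H\sum_{i=1}^Hw(n+i)e(i\theta)\Bigr|\le H^{-\kappa/5}N
\quad\text{for all }\theta\in\GT.
\end{displaymath}
\end{theorem}

The \emph{spectral measure} of $f\in L^2(m)$ is the measure $\sigma_f$ on
$\GT$ such that $\int e(n\theta)\,d\sigma_f=\langle f\circ U^n,f\rangle$. For a
Borel set $E$, the number $\sigma_f(E)^{1/2}$ is the norm of an orthogonal
projection of $f$. It is therefore a continuous seminorm of $f$.

We say that a finite measure $\sigma$ on $\GT$ has \emph{dimension zero} if,
for every $\eta>0$, there are arbitrarily large integers $H$ and sets $E$,
formed of at most $H^\eta$ intervals of length $1/H$, with
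$\sigma(\GT\setminus E)\le\eta$. A purely atomic measure has dimension zero.

\begin{proposition}\label{propDimZero}
If $\sigma_f$ has dimension zero, then $\|f\|_\mu=0$.
\end{proposition}
\begin{proof}
Let $\kappa,H$ be as in Theorem~\ref{thMRT} and let $E$ be a union of at most
$H^{\kappa/10}$ intervals of length $1/H$. Let $E'$ be the open set obtained
by tripling these intervals. Let $g$ be a step function, let $u_j,N_j$ be as
in~\eqref{eqTest}, and let $w_j$ be given by Theorem~\ref{thMRT} with $N=N_j$.
Consider the measures
\begin{displaymath}
\sigma_j=\frac1{N_j}\Bigl|\sum_{n\le N_j}u_j(n)e(-n\theta)\Bigr|^2d\theta,\qquad
\nu_j=\frac1{N_j}\Bigl|\sum_{n\le N_j}w_j(n)e(-n\theta)\Bigr|^2d\theta.
\end{displaymath}
Since $M_j\to\infty$, a subsequence of $\sigma_j$ converges weakly to the
spectral measure of $g$ relative to some invariant probability measure. By
Proposition~\ref{propMeasures}, the latter has an invariant density bounded by
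$d$. Hence the limit is at most $d\sigma_g$ and, along the subsequence,
\begin{displaymath}
\limsup\sigma_j(\GT)\le d\|g\|_2^2,\qquad
\limsup\sigma_j(\GT\setminus E')\le d\,\sigma_g(\GT\setminus E).
\end{displaymath}

One has $|\sum_{i=1}^He(i\theta)|\ge H/2$ for $|\theta|\le1/(2H)$. Thus, by
Parseval's identity, an interval of length $1/H$ with center $\theta_0$ has
$\nu_j$-measure at most
\begin{displaymath}
\frac4{N_j}\sum_{n\in\Z}\Bigl|\frac1H\sum_{i=1}^Hw_j(n+i)e(-i\theta_0)\Bigr|^2
\le4H^{-\kappa/5}.
\end{displaymath}
Consequently $\nu_j(E')\le12H^{-\kappa/10}$, while $\nu_j(\GT)\le1$.

Write $\mu=w_j+(\mu-w_j)$ in~\eqref{eqTest}. We apply the Cauchy--Schwarz
inequality directly to the second term. For the first one, we use Parseval's
identity and apply the Cauchy--Schwarz inequality separately on $E'$ and on
its complement. We obtain
\begin{displaymath}
\|g\|_\mu\le\sqrt d\,\Bigl((C_0\kappa)^{1/2}\|g\|_2
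+4H^{-\kappa/20}\|g\|_2+\sigma_g(\GT\setminus E)^{1/2}\Bigr).
\end{displaymath}
By continuity, this inequality holds for all $g\in L^2(m)$. Take $g=f$ and
choose $H,E$ with $\sigma_f(\GT\setminus E)\le\kappa/10$. The conclusion
follows by letting $H\to\infty$ and then $\kappa\to0$.
\end{proof}

\subsection{Joinings of prime powers}
We need the criterion of~\cite{Katai,BSZ} for measurable functions, and we
recall its proof in this setting.

\begin{proposition}\label{propKatai}
Let $f$ be a bounded measurable function on $Y$. Assume that, for all but
finitely many pairs $(p,q)$ of distinct primes, one has
$\int f\otimes\bar f\,d\rho=0$ for every ergodic joining $\rho$ of $U^p$ and
$U^q$. Then $\|f\|_\mu=0$.
\end{proposition}
\begin{proof}
We may assume that $|f|\le1$. Let $\mathcal P$ be a finite set of primes
containing no exceptional pair, with $L=\sum_{p\in\mathcal P}1/p\ge1$. The
number $t(n)$ of divisors of $n$ in $\mathcal P$ satisfies
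$\sum_{n\le N}(t(n)-L)^2\le LN+O_{\mathcal P}(1)$. Moreover,
$\mu(pn)=-\mu(n)$ unless $p$ divides $n$. Thus, for a sequence $u$ bounded by
$1$ and $N$ large,
\begin{displaymath}
\Bigl|\frac1N\sum_{n\le N}\mu(n)u(n)\Bigr|\le\frac3{\sqrt L}
+\frac1{LN}\sum_{n\le N}\Bigl|\sum_{p\in\mathcal P,\ p\le N/n}u(pn)\Bigr|.
\end{displaymath}
By the Cauchy--Schwarz inequality, the right side is at most
\begin{equation}\label{eqKatai}
\frac4{\sqrt L}+\Bigl(\sum_{p\ne q}\frac1N
\Bigl|\sum_{n\le N/\max(p,q)}u(pn)\overline{u(qn)}\Bigr|\Bigr)^{1/2}.
\end{equation}

Let $g$ be a step function with $|g|\le1$ and $\|f-g\|_2\le\eta$. By ergodic
decomposition and Proposition~\ref{propMeasures}, any joining $\rho$ of $U^p$
and $U^q$, for distinct $p,q\in\mathcal P$, satisfies
$|\int g\otimes\bar g\,d\rho|\le(p+q)d\eta$. Hence the averages of
$g\otimes\bar g$ along all long enough orbit segments of $U^p\times U^q$ have
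modulus at most $2(p+q)d\eta$.

We apply~\eqref{eqKatai} to the sequences $u_j$ of~\eqref{eqTest}. The range
of $n$ in the inner sum splits into $O(N_j/M_j)$ intervals on which neither
$pn$ nor $qn$ changes block. On each of them, the sum is a constant of modulus
$1$ times a sum of $g\otimes\bar g$ along an orbit segment. The intervals
shorter than $\sqrt{M_j}$ have total length $o(N_j)$. Therefore
$\|g\|_\mu\le4/\sqrt L+O_{\mathcal P}(\sqrt\eta)$. Letting $\eta\to0$, we
obtain $\|f\|_\mu\le4/\sqrt L$, and $L$ can be taken arbitrarily large.
\end{proof}

\section{Monodromy of rectangles}\label{secRectangles}
In this section we fix a component $Y_0$ and denote by $m_0$ its ergodic
measure. Let $G_0$ be the stabilizer of $Y_0$ in $G$.

The \emph{base} is the set $B=\{(x,0,\gamma)\}$, identified with $\GT\times G$.
The first return map to $B$ is $U_B(x,\gamma)=(x+\alpha,\gamma\psi(x))$. It
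preserves the normalized restriction $m_B$ of $m_0$ to $B$, which projects on
the Lebesgue measure of $\GT$. A function or a subset of $B$ is extended to
$Y$ by ignoring the coordinate $i$. For such sets, $m_0\le(\max r)\,m_B$.

Set $\tau_\delta(x,i,\gamma)=(x+\delta,i,\gamma)$. This map is defined on all
of $B$, and on $Y$ outside a set of measure $O(|\delta|)$, where we extend it
by the identity. Translations are continuous in $L^1$ and $L^2$. Thus, when
$\delta\to0$, one has $f\circ\tau_\delta\to f$ in $L^2(m)$ for bounded $f$,
and the image of $m_B$ by $\tau_\delta$ tends to $m_B$ in total variation.

Let $k_n$ be the denominators of the convergents of $\alpha$ and let
$\delta_n$ be the representative of $k_n\alpha$ in $]-1/2,1/2]$. Recall that
$k_{n+2}\ge2k_n$ and
\begin{equation}\label{eqConvergents}
\frac1{2k_{n+1}}<|\delta_n|<\frac1{k_{n+1}}.
\end{equation}
Any $k_n$ consecutive points of an orbit of the rotation are at mutual
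distance more than $1/(2k_n)$. Set $r_k(x)=\sum_{i<k}r(x+i\alpha)$. Let
$\bar r$ be the mean of $r$ and let $v$ be its total variation on the circle.
The Denjoy--Koksma inequality~\cite[Chapter VI]{Herman} states that
\begin{equation}\label{eqDK}
|r_{k_n}(x)-k_n\bar r|\le v\quad\text{for all }x\text{ and }n.
\end{equation}

\subsection{Rectangles}
Consider the step function $\varphi=(-r,\psi)$ from $\GT$ into $\Gamma$. We fix
$s\ge1$ \emph{break points} outside which it is locally constant. Set
$\varphi_k(x)=\varphi(x)\varphi(x+\alpha)\cdots\varphi(x+(k-1)\alpha)$. For
$\xi=(x,\gamma)$, define
\begin{displaymath}
V_k(\xi)=\gamma\varphi_k(x)\gamma^{-1},\qquad
\omega_{\delta,\ell}(\xi)=\gamma\varphi_\ell(x+\delta)\varphi_\ell(x)^{-1}\gamma^{-1}.
\end{displaymath}
It results from the definition of $U$ that, for $\xi=(x,i,\gamma)$ with
$i<r(x+k\alpha)$,
\begin{equation}\label{eqReturn}
\xi=V_k(\xi)\,\tau_{k\alpha}(\xi).
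\end{equation}
The element $\omega_{\delta,\ell}(\xi)$ of $\Gamma$ is the \emph{monodromy} of
the rectangle of width $\delta$ and height $\ell$ based at $\xi$. It compares
the orbits of $\xi$ and $\tau_\delta\xi$ after $\ell$ returns to the base.

Using $\varphi_{k+\ell}(x)=\varphi_\ell(x)\varphi_k(x+\ell\alpha)$ and the fact
that $\Z$ is central in $\Gamma$, one verifies the identities
\begin{align}
V_{k+\ell}(\xi)&=V_k(U_B^\ell\xi)\,V_\ell(\xi),\label{eqCocycle}\\
V_k(U_B^\ell\xi)&=V_k(\xi)\,\omega_{k\alpha,\ell}(\xi),\label{eqChange}\\
\omega_{\delta,\ell+\ell'}(\xi)&=\omega_{\delta,\ell}(\xi)\,
\omega_{\delta,\ell'}(U_B^\ell\xi),\label{eqVertical}\\
\omega_{\delta+\delta',\ell}(\xi)&=\omega_{\delta',\ell}(\tau_\delta\xi)\,
\omega_{\delta,\ell}(\xi).\label{eqHorizontal}
\end{align}
If none of the $\ell$ arcs from $x+i\alpha$ to $x+i\alpha+\delta$, for
$0\le i<\ell$, contains a break point, then $\omega_{\delta,i}(\xi)=1$ for all
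$i\le\ell$. Thus
\begin{equation}\label{eqArea}
m_B\{\xi\mid\omega_{\delta,i}(\xi)\ne1\text{ for some }i\le\ell\}\le s\ell|\delta|.
\end{equation}
Together with~\eqref{eqChange} and~\eqref{eqVertical}, this shows that the
sets defined by a condition on $V_k$ are almost invariant for $U$ when
$\|k\alpha\|\to0$. The same holds for the sets defined by a condition on
$\omega_{\delta,\ell}$ when $\delta\to0$.

Finally, if $\ell\le k_n$ and $|\delta|\le1/(2k_n)$, each break point belongs
to at most one of the arcs above. Then $\omega_{\delta,\ell}$ takes its values
in the finite set
\begin{displaymath}
\Gamma_0=\{(a,g)\in\Gamma\mid|a|\le v\}.
\end{displaymath}
More generally, by~\eqref{eqVertical} and~\eqref{eqHorizontal}, the values of
$\omega_{\delta,\ell}$ stay in a finite set as long as $\ell/k_n$ and
$k_n|\delta|$ are bounded.

\subsection{The monodromy group}
A sequence of integers $n_j\to\infty$ is \emph{admissible} if, with
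$L_j=k_{n_j}$, the two following conditions hold.
\begin{enumerate}
\item[(i)] For each $l\ge0$, the sequence $L_j\delta_{n_j+l}$ converges to a
nonzero limit $a_l$.
\item[(ii)] For all $a\in\R$ and $b>0$, the distribution of
$\omega_{a/L_j,\lfloor bL_j\rfloor}$ under $m_B$ converges to a probability
measure $P_{a,b}$ on $\Gamma$.
\end{enumerate}
Note that $a_l\to0$ as $l\to\infty$, and that $P_{a,b}$ has finite support.

By~\eqref{eqVertical}, \eqref{eqHorizontal} and~\eqref{eqArea}, the
distributions in (ii) are asymptotically equicontinuous in $(a,b)$. In view
of~\eqref{eqConvergents}, a diagonal argument shows that $(n_j)$ has an
admissible subsequence as soon as $k_{n_j+l}/k_{n_j}$ is bounded in $j$ for
each $l$.

The \emph{monodromy group} is the subgroup $\Delta$ of $\Gamma$ generated by
the supports of all the measures $P_{a,b}$, for all admissible sequences. It
is trivial if there is no admissible sequence. Since every subgroup of
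$\Z\times G$ is finitely generated, finitely many admissible sequences suffice
to generate $\Delta$.

\begin{example}\label{exGolden}
Let $G$ be trivial, $\alpha=(3-\sqrt5)/2$ and $r=1+\one_{[0,1/2[}$. There is
$c>0$ such that $\|\ell\alpha-1/2\|\ge c/(|\ell|+1)$ for all $\ell\in\Z$. Hence
a small enough rectangle meets at most one break point, and its monodromy is
$\pm1$ with probability $2|a|b$. Thus $\Delta=\Z$.
\end{example}

\begin{example}\label{exLiouville}
If the partial quotients of $\alpha$ tend to infinity, however slowly, there
is no admissible sequence. Then $\Delta$ is trivial for all $r$ and $\psi$.
\end{example}

\begin{proposition}\label{propNormal}
The group $\Delta$ is contained in $\Z\times G_0$ and is normalized by $G_0$.
\end{proposition}
\begin{proof}
Let $g$ be the $G$-component of $\omega_{\delta,\ell}(\xi)$. One has
$U_B^\ell\tau_\delta\xi=g\,\tau_\delta U_B^\ell\xi$. When $\delta\to0$, both
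$\tau_\delta\xi$ and $\tau_\delta U_B^\ell\xi$ belong to $Y_0$ with probability
tending to $1$, uniformly in $\ell$. In this case $g\in G_0$. The second
assertion holds because $G_0$ preserves $m_B$ and
$\omega_{\delta,\ell}(g'\xi)=g'\omega_{\delta,\ell}(\xi)g'^{-1}$ for $g'\in G$.
\end{proof}

Fix an admissible sequence. For a subgroup $\Lambda$ of $\Gamma$, set
\begin{displaymath}
F_\Lambda(a,b)=P_{a,b}(\Gamma\setminus\Lambda),\qquad
D(\Lambda)=\sup_{a,b>0}\frac{F_\Lambda(a,b)}{ab}.
\end{displaymath}
We now show that, for small rectangles, the probability of a monodromy
outside $\Lambda$ is asymptotically proportional to the area.

\begin{proposition}\label{propArea}
One has $F_\Lambda(-a,b)=F_\Lambda(a,b)$ and
\begin{displaymath}
\lim_{a,b\to0^+}\frac{F_\Lambda(a,b)}{ab}=D(\Lambda)\le s.
\end{displaymath}
Moreover, $D(\Lambda)$ takes finitely many values when $\Lambda$ varies.
\end{proposition}
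\begin{proof}
If a product is outside $\Lambda$, so is one of its factors. The measure $m_B$
is invariant under $U_B$ and asymptotically invariant under $\tau_\delta$.
Thus~\eqref{eqVertical} and~\eqref{eqHorizontal} show that $F_\Lambda$ is
subadditive in each variable. It is even in $a$ because
$\omega_{-\delta,\ell}(\xi)=\omega_{\delta,\ell}(\tau_{-\delta}\xi)^{-1}$.
By~\eqref{eqArea}, we have $F_\Lambda(a,b)\le s|a|b$.

Let $a',b'>0$. Cut a rectangle of size $a'\times b'$ into rectangles of size
$a\times b$ and two remaining strips. This gives
\begin{displaymath}
F_\Lambda(a',b')\le\frac{a'b'}{ab}F_\Lambda(a,b)+s(ab'+a'b).
\end{displaymath}
Hence the lower limit of $F_\Lambda(a,b)/(ab)$ as $a,b\to0^+$ is at least
$F_\Lambda(a',b')/(a'b')$, which proves the formula. For $a\le1/2$ and $b\le1$,
the measure $P_{a,b}$ is supported on $\Gamma_0$. Therefore $D(\Lambda)$
depends only on $\Lambda\cap\Gamma_0$.
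\end{proof}

\subsection{Symmetries of joinings}
Let $p,q$ be distinct primes and let $\rho$ be an ergodic joining of $U^p$ and
$U^q$ concentrated on $Y_0\times Y_0$. Its marginals are bounded by multiples
of $m_0$. Denote by $\Lambda$ the subgroup of $\Gamma\times\Gamma$ formed of
the pairs preserving $\rho$.

For $n\ge1$, set $t_n=\lfloor k_n\bar r\rfloor$ and
\begin{displaymath}
A_n(\xi)=(pt_n,1)V_{pk_n}(\xi),\qquad A'_n(\xi')=(qt_n,1)V_{qk_n}(\xi').
\end{displaymath}
By~\eqref{eqDK}, these functions take their values in a finite subset of
$\Gamma$ independent of $n$. By~\eqref{eqReturn}, outside a set of
$\rho$-measure tending to zero,
\begin{equation}\label{eqCommonTime}
U^{pt_n}\xi=A_n(\xi)\,\tau_{p\delta_n}\xi,\qquad
U^{qt_n}\xi'=A'_n(\xi')\,\tau_{q\delta_n}\xi'.
\end{equation}

\begin{lemma}\label{lemSymmetry}
The $\rho$-measure of the set of $(\xi,\xi')$ such that
$(A_n(\xi),A'_n(\xi'))\notin\Lambda$ tends to $0$.
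\end{lemma}
\begin{proof}
Let $(A,A')\in\Gamma\times\Gamma$ and let $E_n$ be the set where $A_n=A$ and
$A'_n=A'$. Assume that $\rho(E_n)\to c>0$ along a subsequence. It is enough to
prove that $(A,A')\in\Lambda$.

Set $W=U^p\times U^q$. The sets $E_n$ are almost invariant for $W$, and thus so
are the sets $W^{t_n}E_n$. Let $F$ be a product of step functions of the two
coordinates. By Lemma~\ref{lemAlmost},
\begin{displaymath}
\int_{E_n}F\circ W^{t_n}\,d\rho=\int_{W^{t_n}E_n}F\,d\rho\longrightarrow
c\int F\,d\rho.
\end{displaymath}
By~\eqref{eqCommonTime} and the absolute continuity of the marginals, the left
side differs by $o(1)$ from $\int_{E_n}F(A\xi,A'\xi')\,d\rho$. By
Lemma~\ref{lemAlmost} again, this tends to $c\int F(A\xi,A'\xi')\,d\rho$.
Hence $(A,A')$ preserves $\rho$.
\end{proof}

\begin{theorem}\label{thJoinings}
For all but finitely many pairs $(p,q)$ of distinct primes, every ergodic
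joining of $U^p$ and $U^q$ concentrated on $Y_0\times Y_0$ is invariant under
$\Delta\times\{1\}$.
\end{theorem}
\begin{proof}
With the above notation, set
\begin{displaymath}
\Lambda_1=\{A\mid(A,1)\in\Lambda\},\qquad\Lambda_2=\{A'\mid(1,A')\in\Lambda\}.
\end{displaymath}
For $(A,A')\in\Lambda$, one has $A\in\Lambda_1$ if and only if
$A'\in\Lambda_2$.

Fix an admissible sequence $(n_j)$, an integer $l\ge0$ and a real $b>0$. Set
$n=n_j+l$ and $z_j=\lfloor b\bar rL_j\rfloor$. We apply
Lemma~\ref{lemSymmetry} at the two points $(\xi,\xi')$ and
$(U^{pz_j}\xi,U^{qz_j}\xi')$, which have the same distribution. With
$\rho$-probability tending to $1$, the pair
\begin{equation}\label{eqPair}
\bigl(A_n(\xi)^{-1}A_n(U^{pz_j}\xi),\ A'_n(\xi')^{-1}A'_n(U^{qz_j}\xi')\bigr)
\end{equation}
belongs to $\Lambda$.

Since $r_\ell/\ell$ tends uniformly to $\bar r$, the orbit of $\xi$ returns
$\ell=pbL_j+o(L_j)$ times to the base in $pz_j$ steps, uniformly in $\xi$.
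By~\eqref{eqChange}, the first component of~\eqref{eqPair} is
$\omega_{p\delta_n,\ell}(\xi)$. Now $\delta_n=(a_l+o(1))/L_j$. Thus,
by~\eqref{eqVertical}, \eqref{eqHorizontal} and~\eqref{eqArea}, this component
is equal to
\begin{displaymath}
\omega_{pa_l/L_j,\lfloor pbL_j\rfloor}(\xi)
\end{displaymath}
with probability tending to $1$.

The sets where this monodromy is outside $\Lambda_1$ are almost invariant for
$U$. Both $m_B$ and the first marginal of $\rho$ are absolutely continuous
with respect to the ergodic measure $m_0$. By Lemma~\ref{lemAlmost}, they give
to these sets the same limiting measure, namely $F_{\Lambda_1}(pa_l,pb)$. The
same argument applies to the second component of~\eqref{eqPair}. As the first
component is outside $\Lambda_1$ exactly when the second one is outside
$\Lambda_2$, we obtain
\begin{displaymath}
F_{\Lambda_1}(pa_l,pb)=F_{\Lambda_2}(qa_l,qb).
\end{displaymath}
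Divide by $|a_l|b$ and let $l\to\infty$ and $b\to0$. By
Proposition~\ref{propArea},
\begin{equation}\label{eqMismatch}
p^2D(\Lambda_1)=q^2D(\Lambda_2).
\end{equation}

The function $D$ takes its values in a finite set depending only on the
admissible sequence, and the ratio $q^2/p^2$ determines the pair $(p,q)$.
Thus, apart from finitely many pairs, \eqref{eqMismatch} forces
$D(\Lambda_1)=0$. This means that $\Lambda_1$ contains the supports of all the
measures $P_{a,b}$. Since finitely many admissible sequences generate
$\Delta$, we conclude that $\Delta\subset\Lambda_1$ for all but finitely many
pairs.
\end{proof}

\subsection{The spectrum of invariant functions}
Theorem~\ref{thJoinings} gives no information on the functions invariant under
$\Delta$. We show that such functions are locally periodic at almost all
scales. We assume in this subsection that $\Delta\subset G$.

Let $K\ge d$ be a power of $2$ and let $\varepsilon>0$. We call an integer $H$
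\emph{stable} (for $K$ and $\varepsilon$) if there is an $n$ such that
$Kk_n\le H$, $H|\delta_n|\le k_n^{1/2}$ and
\begin{equation}\label{eqStable}
m_B\{\xi\mid\omega_{\delta_n,ik_n}(\xi)\in\Delta
\text{ for }0\le i\le H/k_n\}\ge1-\varepsilon.
\end{equation}
The second condition implies that $n\to\infty$ when $H\to\infty$.

\begin{lemma}\label{lemStable}
The set $Z$ of integers $l\ge0$ such that $2^l$ is not stable has density zero.
\end{lemma}
\begin{proof}
Let $k_n\le H<k_{n+1}$. If $Kk_n\le H\le\varepsilon k_{n+1}/s$, then $H$ is
stable by~\eqref{eqConvergents} and~\eqref{eqArea}. Thus, for $l\in Z$, the
integer $2^l$ is within a factor $C_1=\max(K,s/\varepsilon)$ of some
denominator $k_n$.

Assume that $Z$ has positive upper density. Averaging the shifts of
$\one_Z\in\{0,1\}^\Z$, we obtain in the limit a shift-invariant probability
measure giving positive mass to the sequences with a $1$ at the origin. By the
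Poincar\'e recurrence theorem, its support contains such a sequence with
infinitely many $1$'s on each side. Hence there are a sequence $l_j\to\infty$
and a set $Z'\subset\Z$, containing $0$ and unbounded in both directions, such
that for each $z\in Z'$ one has $l_j+z\in Z$ for all large $j$.

Using one large negative $z\in Z'$, we find $n_j$ such that the ratio
$2^{l_j}/k_{n_j}$ is bounded and at least $K$. The positive elements of $Z'$
provide arbitrarily many further denominators within a bounded factor of
$k_{n_j}$. Thus $k_{n_j+l}/k_{n_j}$ is bounded for each $l$, and we may assume
that $(n_j)$ is admissible.

For each fixed $i\ge1$, the distribution of $\omega_{\delta_{n_j},ik_{n_j}}$
tends to $P_{a_0,i}$, which is supported on $\Delta$. Only boundedly many
values of $i$ occur in~\eqref{eqStable} for $H=2^{l_j}$ and $n=n_j$, and
$H|\delta_n|$ is bounded. Therefore $2^{l_j}$ is stable for large $j$. This
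contradicts $l_j\in Z$.
\end{proof}

\begin{theorem}\label{thSpectrum}
Assume that $\Delta\subset G$. Let $f$ be a bounded function, vanishing
outside $Y_0$ and invariant under $\Delta$. Then $\sigma_f$ has dimension zero.
\end{theorem}
\begin{proof}
We may assume that $\|f\|_2=1$. The letter $C$ denotes constants which depend
on $U$ and $f$, but not on $K$, $\varepsilon$ or $H$.

Let $H$ be a large stable power of $2$ and let $n$ be as in the definition.
Set $k=k_n$, $\delta=\delta_n$ and $M=\lfloor H/(dk)\rfloor\ge1$. Write
$V_k(\xi)=(-h(\xi),g(\xi))$. By~\eqref{eqDK}, the function $h=r_k$ takes at
most $2v+1$ values. They lie between $k$ and $k\max r$. By~\eqref{eqReturn},
one has $g(\xi)\in G_0$ whenever $\xi$ and $\tau_\delta\xi$ are in $Y_0$, and
thus with probability $1-o(1)$ as $H\to\infty$.

Suppose that $g(\xi)\in G_0$ and that $\xi$ belongs to the set
in~\eqref{eqStable}. By~\eqref{eqChange},
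\begin{equation}\label{eqPersist}
V_k(U_B^{ik}\xi)\in V_k(\xi)\Delta\quad\text{for }0\le i\le dM.
\end{equation}
The element $g(\xi)$ normalizes $\Delta$ by Proposition~\ref{propNormal}, and
$g(\xi)^d=1$. Hence~\eqref{eqCocycle} gives
$V_{idk}(\xi)\in(-idh(\xi),1)\Delta$ for $0\le i\le M$. By~\eqref{eqReturn},
for each such $i$ and outside a further set of measure $o(1)$,
\begin{displaymath}
U^{idh(\xi)}\xi\in\Delta\,\tau_{id\delta}(\xi).
\end{displaymath}
The function $h$ takes the same value at this point and at $\xi$,
by~\eqref{eqPersist}. Moreover, $|id\delta|\le H|\delta|/k\le k^{-1/2}$, so
that $\|f\circ\tau_{id\delta}-f\|_2=o(1)$ uniformly in $i$.

For a value $y$ of $h$, set $f_y=f\one_{\{h=y\}}$. Since $f$ is invariant under
$\Delta$, we have shown that, for $H$ large enough,
\begin{displaymath}
\operatorname{Re}\langle f_y\circ U^{idy},f_y\rangle\ge\|f_y\|_2^2-C\varepsilon
\quad\text{for }0\le i<M.
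\end{displaymath}
We average over $i$. As $|M^{-1}\sum_{i<M}e(idy\theta)|\le1/2$ when
$\|dy\theta\|\ge1/M$, the set of these $\theta$ has $\sigma_{f_y}$-measure at
most $C\varepsilon$. Since $f$ is the sum of at most $2v+1$ functions $f_y$,
it follows that
\begin{displaymath}
\sigma_f(\GT\setminus\Omega)\le C\varepsilon,\quad\text{where }
\Omega=\bigcup_y\{\theta\mid\|dy\theta\|<1/M\}.
\end{displaymath}
For each $y$, the corresponding set is formed of intervals of length at most
$4/H$, whose centers are at mutual distance at least $1/(dy)\ge K/(CH)$. Thus
a dyadic interval of length $K/H$ contains at most $C$ dyadic intervals of
length $1/H$ meeting $\Omega$.

Let $\mathcal H(H)$ be the entropy of $\sigma_f$ relative to the partition into
dyadic intervals of length $1/H$. We condition on the interval of length
$K/H$, and on whether the interval of length $1/H$ meets $\Omega$. This gives
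\begin{displaymath}
\mathcal H(H)-\mathcal H(H/K)\le C+C\varepsilon\log K
\end{displaymath}
for all large stable powers $H$ of $2$. For the other powers of $2$, the left
side is at most $\log K$. We sum over $H=2^l$ with $\log_2K\le l\le L$. The
sum of the left sides is at least $\mathcal H(2^L/K)\log_2K-O(1)$. By
Lemma~\ref{lemStable}, we obtain
\begin{displaymath}
\limsup_{L\to\infty}\frac{\mathcal H(2^L)}L\le\frac{C+C\varepsilon\log K}{\log_2K}.
\end{displaymath}
Since $K$ and $\varepsilon$ are arbitrary, $\mathcal H(H)=o(\log H)$.

Finally, let $\eta>0$. At most $H^\eta$ dyadic intervals of length $1/H$ have
measure at least $H^{-\eta}$. The other ones have total measure at most
$\mathcal H(H)/(\eta\log H)$, which tends to $0$.
\end{proof}

When $G$ is trivial, the two theorems form a dichotomy. Either the spectral
measures of all bounded functions have dimension zero, as in
Example~\ref{exLiouville}, or the ergodic joinings of almost all pairs of
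prime powers are invariant under a nontrivial power of $U$ acting on one
coordinate, as in Example~\ref{exGolden}.

\section{M\"obius disjointness}\label{secMain}
\subsection{The main result}
We can now combine the two criteria of Section~\ref{secMobius}.

\begin{theorem}\label{thMain}
Let $T$ be an exchange of at most three intervals, or a tower over a rotation.
Let $U$ be $T$ itself, or a skew product of $T$ by a step function with values
in a finite permutation group. Then, for every step function $g$,
\begin{equation}\label{eqShort}
\lim_{M\to\infty}\ \limsup_{N\to\infty}\ \frac1N\sum_{n\le N}\ \sup_\xi
\Bigl|\frac1M\sum_{i=1}^M\mu(n+i)g(U^i\xi)\Bigr|=0.
\end{equation}
In particular,
\begin{equation}\label{eqSarnak}
\lim_{N\to\infty}\ \sup_\xi\Bigl|\frac1N\sum_{n\le N}\mu(n)g(U^n\xi)\Bigr|=0.
\end{equation}
\end{theorem}
\begin{proof}
By Proposition~\ref{propThree}, we may assume that $T$ has finite order or is
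a tower over a rotation. In the first case, $U$ has finite order, so that the
sequences $g(U^i\xi)$ form a finite set of periodic sequences. Each of them is
a linear combination of exponentials, and~\eqref{eqShort} follows from
Theorem~\ref{thMRT}.

In the second case, using the maps~\eqref{eqFactor}, we may assume that $U$ is
in the normal form of Section~\ref{secNormal}. We have to show that
$\|g\|_\mu=0$. It is enough to prove that $\|f\|_\mu=0$ for a bounded function
$f$ vanishing outside a component $Y_0$. Let $\Delta$ be the monodromy group of
this component. We write $f=f_1+f_2$, with $f_1,f_2$ bounded and vanishing
outside $Y_0$, as follows.

If $\Delta\subset G$, let $f_1$ be the average of $f$ over $\Delta$. It
vanishes outside $Y_0$ by Proposition~\ref{propNormal}, and $\sigma_{f_1}$ has
dimension zero by Theorem~\ref{thSpectrum}. The average of $f_2$ over $\Delta$
is zero.

If $\Delta\not\subset G$, then $\Delta$ contains an element $(a,g')$ with
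$a\ne0$, and thus it contains $(ad,1)$. Let $f_1$ be the conditional
expectation of $f$ on the factor of $(Y_0,m_0,U)$ generated by the
eigenfunctions. Then $\sigma_{f_1}$ is purely atomic and $\sigma_{f_2}$ has no
atoms. By the mean ergodic theorem, the averages of the functions
$f_2\circ U^{iad}$ tend to $0$ in $L^2(m)$.

In both cases $\|f_1\|_\mu=0$ by Proposition~\ref{propDimZero}. Let $(p,q)$ be
a pair to which Theorem~\ref{thJoinings} applies and let $\rho$ be an ergodic
joining of $U^p$ and $U^q$. The invariant set $Y_0\times Y_0$ has
$\rho$-measure $0$ or $1$. If it has measure $0$, then
$\int f_2\otimes\bar f_2\,d\rho=0$. Otherwise $\rho$ is invariant under
$\Delta\times\{1\}$, and we may replace the first factor $f_2$ in this integral
by any of the above averages. Since the first marginal of $\rho$ is at most
$pd\,m$, the integral is again zero. Thus $\|f_2\|_\mu=0$ by
Proposition~\ref{propKatai}. This proves~\eqref{eqShort}.

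Finally, the average in~\eqref{eqSarnak} differs by $O(M/N)$ from the average
over $n\le N$ of $M^{-1}\sum_{i=1}^M\mu(n+i)g(U^{n+i}\xi)$. Hence
\eqref{eqShort} implies~\eqref{eqSarnak}.
\end{proof}

By uniform approximation, the theorem also holds for uniformly continuous
functions $g$.

\subsection{Natural codings and bifix codes}
For an interval exchange $T$ relative to a partition $(I_a)_{a\in A}$, the
natural coding $\Sigma_T(z)$ is the infinite word whose letter of index $n$ is
the $a$ such that $T^n(z)\in I_a$. The closure of the set of natural codings is
a shift space. This is the topological system to which Sarnak's conjecture
refers.

\begin{corollary}
Sarnak's conjecture holds for the shift space associated with any exchange of
three intervals, and with any transformation $U$ as in Theorem~\ref{thMain}.
\end{corollary}
\begin{proof}
A continuous function on the shift space is a uniform limit of functions
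depending on finitely many letters. Composed with the natural coding, these
are step functions. Every prefix of a point of the shift space is a prefix of
a natural coding. Since~\eqref{eqSarnak} is uniform in $\xi$, it holds at all
points of the shift space.
\end{proof}

Let now $T$ be regular and let $S$ be the set of factors of its natural
codings. Let $X\subset S$ be a finite $S$-maximal bifix code. Every natural
coding factorizes uniquely as $x_0x_1\cdots$ with $x_i\in X$. We call
$c_n=|x_0\cdots x_{n-1}|$ its \emph{cutting points}.

\begin{corollary}\label{corBifix}
Let $T$ be a regular exchange of two or three intervals and let $X$ be a finite
$S$-maximal bifix code. Then
\begin{displaymath}
\frac1N\sum_{n\le N}\mu(c_n)\longrightarrow0,
\end{displaymath}
uniformly over the natural codings of $T$.
\end{corollary}
\begin{proof}
By~\cite[Section 4.4]{BDDLPRR}, the code $X$ is a basis of a subgroup of finite
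index of the free group. Moreover, if $U$ is the skew product of $T$ given by
the action on the cosets, the cutting points of $\Sigma_T(z)$ are the return
times of $(z,1)$ to $I\times\{1\}$. Thus
\begin{displaymath}
\sum_{n\le N}\mu(c_n)=\sum_{i\le c_N}\mu(i)\one_{I\times\{1\}}(U^i(z,1)).
\end{displaymath}
Since $N\le c_N\le N\max_{x\in X}|x|$, the conclusion follows
from~\eqref{eqSarnak}.
\end{proof}

\begin{example}
The set $X=\{a,\ baab,\ babaabab,\ babaabaabab\}$ is an $S$-maximal bifix code
of the Fibonacci set, and the group acting on the cosets is the symmetric group
on three points~\cite{BDDLPRR}. By Corollary~\ref{corBifix}, the M\"obius
function has mean zero along the lengths of the prefixes of the Fibonacci word
which belong to $X^*$.
\end{example}

The rotation enters the proof through~\eqref{eqDK}, which provides times $t_n$
at which $U^p$ and $U^q$ both come back close to finitely many symmetries. A
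general interval exchange need not have such times. In particular,
Theorem~\ref{thMain} applies to the skew product attached to a bifix code, but
in general not to its first return map, which produces the decoded word.

\end{document}
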